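\documentclass[a4paper,10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\renewcommand{\AA}{\mathbb{A}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Ql}{\overline{\mathbb{Q}}_\ell}
\newcommand{\kk}{\Bbbk}
\newcommand{\Msp}{\mathcal{M}}
\newcommand{\ICS}{\mathcal{IC}}
\newcommand{\DTS}{\mathcal{DT}}
\newcommand{\Lin}{\mathcal{L}}
\newcommand{\Pot}{\mathcal{P}}
\newcommand{\Four}{\mathcal{F}}
\newcommand{\VV}{\mathcal{V}}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
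\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Gl}{GL}
\DeclareMathOperator{\Sl}{SL}
\DeclareMathOperator{\PGl}{PGL}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\BPS}{BPS}
\DeclareMathOperator{\Ka}{K}
\DeclareMathOperator{\Ho}{H}

\title[DT-theory over finite fields]{Donaldson--Thomas theory over finite fields and a noncommutative Deligne theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the exponential sums attached to a symmetric quiver with potential over a finite field, which are the arithmetic form of its Donaldson--Thomas invariants. After proving the integrality theorem for these sums in every characteristic, we obtain two results. The first extends Deligne's theorem on exponential sums to noncommutative polynomials. The amount of cancellation is controlled by the semisimple modules over the Jacobi algebra of the leading term, and the BPS cohomology is pure and concentrated in one degree if these modules are trivial. The second says that over the space of potentials of large degree, the BPS cohomologies of different dimension vectors have full and independent projective monodromy. This yields a joint Sato--Tate law for exponential sums over matrices of different sizes.
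\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Donaldson--Thomas invariants began as virtual counts of stable sheaves on a Calabi--Yau 3-fold \cite{Thomas}. They were extended to strictly semistable objects by Joyce and Song \cite{JS} and by Kontsevich and Soibelman \cite{KS1}, \cite{KS2}. In the version of \cite{KS2}, the invariants of a quiver with potential $W$ are the cohomological counterpart of the matrix integrals of $\exp(\Tr W)$.

For a symmetric quiver with zero potential, Meinhardt and Reineke \cite{MeRe} identified the invariants with the intersection cohomology of the coarse moduli space. Davison and Meinhardt \cite{DM1}, \cite{DM2} then showed that a potential enters only through a vanishing cycle functor applied to the intersection complex. The resulting groups are known as BPS cohomology. Over $\CC$, this theory has since been extended to a large class of stacks \cite{Kinjo}, \cite{BDIKP}. For zero potential, it has been related to $p$-adic integration in \cite{GWZ}.

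These results break the cohomology of a stack into BPS pieces. They do not say how the pieces vary with the potential, or whether further relations hold among them. Over a finite field such questions become questions about exponential sums. For commutative polynomials the answers are classical: Deligne \cite{Weil1} proved square root cancellation when the leading form is nonsingular, and Katz treated singular leading forms \cite{Ka1} and monodromy \cite{Ka3}. For sums over matrices, the sharp results known to us concern special phases, see for instance \cite{Kondo}, \cite{ET} and \cite{BSW}.

This paper treats arbitrary potentials. Let $Q$ be a symmetric quiver with Euler form $\chi$, let $\kk$ be a field with $q$ elements and characteristic $p$, and let $\psi$ be a nontrivial additive character of $\kk$. Write $X_d$ for the affine space of representations of dimension vector $d$, $G_d$ for the base change group, and $\Msp_d=X_d/\!\!/G_d$. We are interested in
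\[ S_d(W)=\sum_{x\in X_d(\kk)}\psi\big(\Tr W(x)\big). \]
If $Q$ has one vertex and $m$ loops, then $W$ is a noncommutative polynomial in $m$ variables, and the sum runs over all $m$-tuples of $d\times d$ matrices.

Let $\ICS_d$ be the $\ell$-adic intersection complex of $\Msp_d$, normalized to be perverse of weight zero. If there is no absolutely simple representation of dimension $d$ over $\bar\kk$, we put $\ICS_d=0$ instead. With $\Lin_\psi$ the Artin--Schreier sheaf, define
\[ \BPS^i_d(W)=\Ho^i_c\big(\Msp_{d,\bar\kk},\ICS_d\otimes\Lin_\psi(\Tr W)\big). \]
Our starting point is the finite field form of the main theorems of \cite{MeRe} and \cite{DM1}. The shape of the formula is theirs. We give a short proof that works for every $p$.

\begin{theorem}[Integrality]\label{thmA}
For every potential $W$,
\[ \sum_d (-q^{1/2})^{\chi(d,d)}\frac{S_d(W)}{|G_d(\kk)|}\,t^d=\prod_{d\ne0}\prod_{j\ge0}\prod_{i}\det\big(1-q^{-j-1/2}t^d\Fr\mid\BPS^i_d(W)\big)^{(-1)^i}. \]
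\end{theorem}

To state the first main result, give the arrows positive integer weights. Write $W=W_1+\ldots+W_D$ as a sum of homogeneous parts, with $D\ge2$. Let $\delta_d$ be the dimension of the variety of \emph{semisimple} $d$-dimensional modules over the Jacobi algebra of $W_D$, taken up to isomorphism. Put $\nu_d=\dim X_d+\dim G_d-1$.

\begin{theorem}[Noncommutative Deligne theorem]\label{thmB}
The group $\BPS^i_d(W)$ vanishes unless $0\le i\le\delta_d$, and
\[ |S_d(W)|\le C\,q^{(\nu_d+\delta_d)/2} \]
with $C$ depending only on $Q$, $d$ and $D$. If $\delta_d=0$, then $\BPS^0_d(W)$ is pure of weight zero.
\end{theorem}

Some comments are in order. The summand of $S_d(W)$ is constant on orbits, so $q^{\nu_d/2}$ is what square root cancellation between free orbits of $G_d/\GG_m$ would give. For $d=1$ one recovers the estimates of Deligne and Katz. For larger $d$, the classical estimate has the dimension of the entire critical locus of $\Tr W_D$ in place of $\dim G_d-1+\delta_d$. Consider $m$ loops of weight one and $D\ge3$. Then this locus has dimension at least $m\lfloor d^2/4\rfloor$ whatever $W$ is, because tuples whose pairwise products vanish are critical. Theorem \ref{thmB} says that nilpotent critical points cost nothing, no matter how many there are.

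The second main result says that Theorem \ref{thmA} is the complete decomposition, and that the exponent $\nu_d/2$ is sharp. Let $\Pot_D$ be the affine space over $\FF_p$ of potentials involving cycles of length at most $D$. Let $\Sigma_n$ be the set of dimension vectors of total dimension at most $n$ for which there are infinitely many simple representations over $\overline{\FF}_p$. For $m\ge2$ loops this is $\{1,\ldots,n\}$.

\begin{theorem}[Independence]\label{thmC}
Assume $p>10n$ and $D\ge200n^2$. There is a dense open subset $U\subset\Pot_D$ with the following properties.
\begin{enumerate}
\item For $d\in\Sigma_n$ and $W\in U$, the group $\BPS^i_d(W)$ vanishes for $i\ne0$. The groups $\BPS^0_d(W)$ form a lisse sheaf $\VV_d$ on $U$, pure of weight zero and of rank $r_d\ge5$.
\item The geometric monodromy group of $\bigoplus_{d\in\Sigma_n}\VV_d$ contains $\prod_{d\in\Sigma_n}\Sl(r_d)$.
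\item Choose $W\in\Pot_D(\FF_q)$ uniformly at random, and let $q$ tend to infinity through powers of $p$. Then $(q^{-\nu_d/2}|S_d(W)|)_{d\in\Sigma_n}$ converges in law to $(|\Tr g_d|)_{d\in\Sigma_n}$, where the $g_d$ are independent Haar distributed unitary matrices of size $r_d$.
\end{enumerate}
\end{theorem}

For one loop, Theorem \ref{thmA} expresses all matrix sums through the Frobenius eigenvalues of the scalar sum. By Theorem \ref{thmC}, nothing of this kind survives for a general potential in two or more variables.

The limits of these results should be stated plainly. Theorem \ref{thmC} needs the degree and the characteristic to grow with $n$. Theorem \ref{thmB} has no such restriction, but we do not determine $\delta_d$ for a general potential of fixed degree. We also work with $\ell$-adic sheaves throughout, and prove nothing about the conjectures of \cite{DM1} on the Grothendieck ring of varieties.

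Here are the ideas of the proofs. For Theorem \ref{thmA}, we replace the generating series by its inverse, which is explicit by a M\"obius inversion of Mozgovoy and Reineke \cite{MoRe}. The smallness estimate of \cite{MeRe} then becomes a one-line inequality. For Theorem \ref{thmB}, we degenerate $W$ to its leading term over an affine line. The total space is a cone, which allows us to read off the cohomology from a complex supported on the semisimple Jacobi modules. For Theorem \ref{thmC}, we observe that $\VV_d$ is a Fourier transform of $\ICS_d$. Tensor products of the $\VV_d$ then correspond to direct sums of representations, and the Jordan--H\"older theorem computes their endomorphisms. Finding monodromy groups from such moments is the method of Larsen and Katz \cite{Ka3}. Our use of unique decomposition parallels the use of Sidon sets in \cite{FFK}.

Section 2 fixes the notation for moduli spaces, framings and potentials. Section 3 introduces the $\lambda$-ring of trace functions. Theorems \ref{thmA}, \ref{thmB} and \ref{thmC} are proved in sections 4, 5 and 6 respectively.

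\section{Moduli of quiver representations}

\subsection{The setting}

Let $Q$ be a finite quiver with vertex set $I$, having as many arrows from $i$ to $j$ as from $j$ to $i$. Its Euler form
\[ \chi(d,e)=\sum_{i\in I}d_ie_i-\sum_{a:i\to j}d_ie_j \]
is then symmetric. It equals $\dim\Hom(V,V')-\dim\Ext^1(V,V')$ for representations $V,V'$ of dimensions $d,e\in\NN^I$. We write $|d|=\sum_id_i$, and $\kk_r$ for the extension of $\kk$ of degree $r$.

The following standard facts hold in any characteristic, cf.\ \cite{King}. The points of $\Msp_d$ over $\kk_r$ or $\bar\kk$ are the isomorphism classes of semisimple representations over that field. The quotient map sends $V$ to its semisimplification $V^{ss}$. The absolutely simple representations form a smooth open subset $\Msp^s_d$, which is empty or of dimension $1-\chi(d,d)$.

By a cone we mean the spectrum of a finitely generated $\NN$-graded $\kk$-algebra with degree zero part $\kk$. A graded morphism of cones is finite if only the vertex maps to the vertex. Scaling the arrows according to their weights makes $\Msp_d$ a cone, whose vertex is the image of the nilpotent representations. Hence
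\[ \oplus:\Msp_d\times\Msp_e\longrightarrow\Msp_{d+e} \]
is finite.

\begin{definition}\label{height}
Let $x=\bigoplus_jE_j^{\oplus m_j}$ be a geometric point of $\Msp_d$, where the $E_j$ are distinct simple representations of dimension vectors $d^j$. We put
\[ w(x)=\sum_jm_j\big(2-\chi(d^j,d^j)\big). \]
\end{definition}

The function $w$ is constructible, additive and Galois invariant.

\begin{lemma}\label{estimates}
In the notation of Definition \ref{height}, the following hold.
\begin{enumerate}
\item $\chi(d,d)-\sum_jm_j(m_j+1)\le-w(x)$.
\item The non-simple points with a given value $w$ form a set of dimension at most $w-2$.
\end{enumerate}
\end{lemma}
\begin{proof}
By Schur's lemma, $\chi(d^j,d^k)\le0$ for $j\ne k$ and $\chi(d^j,d^j)\le1$. So the left side of (1) minus the right side is at most $\sum_j(m_j^2-m_j)(\chi(d^j,d^j)-1)\le0$. The points of a fixed type $(d^j,m_j)_j$ form a set of dimension at most $\sum_j(1-\chi(d^j,d^j))\le w-\sum_jm_j$. This gives (2).
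\end{proof}

\subsection{Framings}

Let $\Hilb_d$ be the moduli space of triples $(V,v_1,v_2)$, where $V$ has dimension $d$ and is generated by the vectors $v_1,v_2\in\bigoplus_iV_i$. It is the free quotient by $G_d$ of an open subset of $X_d\times\AA^{2|d|}$. Thus it is empty or smooth of dimension $2|d|-\chi(d,d)$. The morphism
\[ \pi_d:\Hilb_d\longrightarrow\Msp_d \]
is projective, and its image contains $\Msp_d^s$. See \cite{King} and \cite{ER}.

\subsection{Potentials}

A potential is a linear combination of cycles of positive length, taken up to rotation. The function $\Tr W$ on $X_d$ descends to $\Msp_d$ and is additive with respect to $\oplus$. Its critical points in $X_d$ are the modules over the Jacobi algebra, which is the quotient of the path algebra by the cyclic derivatives of $W$.

For $W=W_1+\ldots+W_D$, let $Y_d\subset\Msp_d$ be the image of the critical locus of $\Tr W_D$. It is closed, and it contains the vertex since $D\ge2$. By definition, $\delta_d=\dim Y_d$. The finite map $\oplus$ sends $Y_d\times Y_e$ into $Y_{d+e}$, so
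\begin{equation}\label{superadd} \delta_d+\delta_e\le\delta_{d+e}. \end{equation}

\section{The $\lambda$-ring of trace functions}

\subsection{Convolution and Adams operations}

Let $\Fun$ be the set of families $f=(f_r)_{r\ge1}$ of complex valued functions $f_r$ on $\bigsqcup_d\Msp_d(\kk_r)$. It is a commutative ring, complete for the grading by $d$, under the convolution product
\[ (fg)_r(x)=\sum_{y\oplus z=x}f_r(y)g_r(z). \]
Restriction of scalars gives maps $\Msp_d(\kk_{rn})\to\Msp_{nd}(\kk_r)$, which send a point to the direct sum of its $n$ conjugates. Let $(\Psi^nf)_r$ be the push-forward of $f_{rn}$ along these maps. The $\Psi^n$ are ring endomorphisms with $\Psi^n\Psi^m=\Psi^{nm}$. They are therefore the Adams operations of a special $\lambda$-ring structure.

For $f$ vanishing in degree zero, put
\[ \Sym(f)=\sum_{n\ge0}\sigma^n(f)=\exp\Big(\sum_{n\ge1}\Psi^n(f)/n\Big). \]
The inverse operation is $\Log(g)=\sum_{n\ge1}\frac{\mu(n)}n\Psi^n(\log g)$.

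Let $\LL^{1/2}$ be the element of degree zero with values $-q^{r/2}$. Then $-\LL^{1/2}$ is a line element, in agreement with the convention of \cite{DM1}.

\subsection{Sheaves}

Fix a prime $\ell\ne p$ and an isomorphism $\Ql\cong\CC$. We use $q^{1/2}$ to define half Tate twists, and write $K\langle n\rangle=K[n](n/2)$. Thus $\ICS_d$ is the intermediate extension of $\Ql\langle1-\chi(d,d)\rangle$ from $\Msp^s_d$. All sheaf operations are derived, and cohomology is taken over $\bar\kk$. We refer to \cite{BBD} for weights and perverse sheaves.

Let $\Ka(\Msp_d)$ be the Grothendieck group of bounded mixed complexes on $\Msp_d$. Taking alternating traces of the geometric Frobenius embeds it into $\Fun$ \cite[1.1.2]{Laumon}. We write $[K]$ for the class of $K$. Verdier duality is an involution of $\Ka(\Msp_d)$ which inverts $\LL^{1/2}$.

The convolution $K*K'=\oplus_*(K\boxtimes K')$ is a symmetric monoidal product with $[K*K']=[K][K']$. As $\oplus$ is finite, it preserves perversity and commutes with duality. If a permutation has cycles of lengths $n_1,n_2,\ldots$, then its composition with Frobenius has trace function $\prod_j\Psi^{n_j}[K]$ on $K^{*n}$. Averaging over $S_n$ gives
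\[ \sigma^n[K]=[(K^{*n})^{S_n}]. \]
In particular, $\sigma^n[K]$ is the class of a complex, and this class is selfdual if $K$ is selfdual.

\subsection{Admissible series}

Let $R$ be a special $\lambda$-ring, and adjoin line elements $-\LL^{1/2}$ and $t_i$ for $i\in I$. A series is called admissible if it has the form
\[ \Sym\Big(\frac{1}{1-\LL}\sum_{d\ne0}f_d\,t^d\Big)\quad\mbox{with }f_d\in R[\LL^{\pm1/2}]. \]
We need the following purely algebraic result.

\begin{theorem}[Kontsevich, Soibelman {\cite[Theorem 9]{KS2}}]\label{admissible}
If $\sum_da_dt^d$ is admissible and $\chi$ is a symmetric integral bilinear form, then $\sum_d\LL^{\chi(d,d)/2}a_dt^d$ is admissible.
\end{theorem}

\section{Donaldson--Thomas functions}

\subsection{The integration map}

Functions on isomorphism classes of representations over $\kk_r$ are multiplied by the Ringel--Hall product $(g\star g')(V)=\sum_{V'\subset V}g(V')g'(V/V')$. Given such a function $g$ for every $r$, define $\int g\in\Fun$ by
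\[ \Big(\int g\Big)_r(x)=(-q^{r/2})^{\chi(d,d)}\sum_{V^{ss}=x}\frac{g(V)}{|\Aut V|}\quad\mbox{for }x\in\Msp_d(\kk_r). \]
The extensions of a fixed $V''$ by a fixed $V'$ form a groupoid of cardinality
\[ |\Ext^1(V'',V')|/|\Hom(V'',V')|=q^{-r\chi(d'',d')}. \]
Since $\chi$ is symmetric, it follows that $\int g\star g'=\int g\cdot\int g'$.

\begin{definition}
Let $A=\int1$ be the integral of the constant function. The Donaldson--Thomas function is
\[ \DTS=\sum_{d\ne0}\DTS_d=(\LL^{1/2}-\LL^{-1/2})\Log A. \]
\end{definition}

Let $\mu(V)$ be the M\"obius number of the lattice of subrepresentations of $V$, and put $B=\int\mu$. By the defining property of $\mu$, we have $BA=1$. Let $s_d\in\Fun$ be the characteristic function of $\Msp^s_d$. The next lemma is a relative version of a computation in \cite{MoRe}.

\begin{lemma}\label{moebius}
The degree $d$ part of $B$ is $\LL^{\chi(d,d)/2}$ times the degree $d$ part of $\Sym\big(\sum_{e\ne0}s_e/(1-\LL)\big)$.
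\end{lemma}
\begin{proof}
The number $\mu(V)$ vanishes unless $V$ is semisimple. Let $V=\bigoplus_EE^{\oplus m_E}$, where $E$ runs through the simple representations over $\kk_r$, and put $q_E=|\End E|$. Then $\mu(V)=\prod_E(-1)^{m_E}q_E^{m_E(m_E-1)/2}$, so
\begin{equation}\label{mu} \frac{\mu(V)}{|\Aut V|}=\prod_E\prod_{i=1}^{m_E}\frac1{1-q_E^i}. \end{equation}
By Euler's identity, this function is
\[ \exp\Big(\sum_E\sum_{k\ge1}\frac{\mathbf 1_{E^{\oplus k}}}{k(1-q_E^k)}\Big). \]
A simple $E$ with $\End E=\kk_{rn}$ corresponds to a Galois orbit of $n$ absolutely simple points. Regarded as a point over $\kk_{rnk}$, each of them restricts to $E^{\oplus k}$. Hence the exponent is $\sum_{N\ge1}\frac1N\Psi^N\big(\sum_es_e/(1-\LL)\big)$.
\end{proof}

\begin{proposition}\label{small}
The function $\DTS_d$ lies in $\Ka(\Msp_d)$. There is a constant $C$ such that
\[ |(\DTS_d)_r(x)|\le C\,q^{r(1-w(x))/2} \]
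for all $r$ and all $x\in\Msp_d(\kk_r)$.
\end{proposition}
\begin{proof}
Apply Theorem \ref{admissible} to $\Sym(\sum_es_et^e/(1-\LL))$ over the free special $\lambda$-ring on symbols $s_e$. Each coefficient of the resulting identity involves only denominators of the form $1-\LL^n$, so we may specialize it to $\Fun$. By Lemma \ref{moebius}, we get $B=\Sym(\sum_df_d/(1-\LL))$, where $f_d$ is a polynomial in the $\sigma^n(s_e)$ over $\ZZ[\LL^{\pm1/2}]$, homogeneous of degree $d$. As $s_e$ is the class of a sheaf, $\DTS_d=\LL^{-1/2}f_d$ lies in $\Ka(\Msp_d)$.

Call $f\in\Fun$ small if $|f_r(x)|\le C_dq^{-rw(x)/2}$ on $\Msp_d(\kk_r)$, with $C_d$ independent of $r$ and $x$. Small functions are closed under convolution and under the $\Psi^n$. Indeed, $w$ is additive and Galois invariant, and a point of $\Msp_d$ has a bounded number of direct sum decompositions. Equation (\ref{mu}) gives
\[ |B_r(x)|\le2^{|d|}q^{r(\chi(d,d)-\sum_jm_j(m_j+1))/2} \]
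in the notation of Definition \ref{height}. So $B$ is small by Lemma \ref{estimates}(1). Therefore $\Log A=-\Log B$ is small, and the estimate follows.
\end{proof}

\subsection{Duality}

For $n\ge1$, put $[n]=(\LL^{n/2}-\LL^{-n/2})/(\LL^{1/2}-\LL^{-1/2})$. This is the class of the selfdual complex $\Ho^*(\PP^{n-1})\langle n-1\rangle$. The following is the PT--DT correspondence of \cite{DM1} in our setting.

\begin{lemma}\label{PTDT}
We have
\[ \sum_d\big[\pi_{d*}\Ql\langle2|d|-\chi(d,d)\rangle\big]=\Sym\Big(\sum_{d\ne0}[2|d|]\,\DTS_d\Big). \]
\end{lemma}
\begin{proof}
Let $T$ be the $\lambda$-ring automorphism of $\Fun$ which multiplies the degree $d$ part by $\LL^{|d|}$. Let $h(V)$ be the number of pairs of vectors generating $V$. Every pair generates a unique subrepresentation, so $(h\star1)(V)=|V|^2$. Integration gives $(\int h)A=T^2A$. Hence $T^{-1}\int h=TA/T^{-1}A$, and these are the two sides of the claimed equation.
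\end{proof}

We can now conclude by a duality argument, as in \cite{MeRe}.

\begin{theorem}\label{DTIC}
For every $d\ne0$, we have $\DTS_d=[\ICS_d]$.
\end{theorem}
\begin{proof}
We use induction on $|d|$ and consider the degree $d$ part of Lemma \ref{PTDT}. Its left side is selfdual, since $\Hilb_d$ is smooth and $\pi_d$ is proper. By induction, the terms on the right other than $[2|d|]\DTS_d$ come from convolutions of symmetric powers of selfdual complexes. As $[2|d|]$ is selfdual and invertible in $\Fun$, the class
\[ \Delta=\DTS_d-[\ICS_d]\in\Ka(\Msp_d) \]
is selfdual.

An absolutely simple point is neither a nontrivial direct sum nor a nontrivial restriction of scalars. So $\Log A=A=\LL^{\chi(d,d)/2}/(\LL-1)$ on $\Msp^s_d$, and $\Delta$ vanishes there.

Suppose that $\Delta\ne0$. Expand $\Delta$ in simple perverse sheaves, and let $Z$ be maximal among the supports which occur. It lies in the complement of $\Msp^s_d$. Put $c=\dim Z$. We can choose a smooth dense open subset $Z'\subset Z$ with the following properties.
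\begin{enumerate}
\item[(a)] $\Delta|_{Z'}=(-1)^c\sum_\alpha n_\alpha[L_\alpha]$, where $n_\alpha\ne0$ and the $L_\alpha$ are distinct irreducible pure lisse sheaves.
\item[(b)] $w\ge c+2$ on $Z'$. This uses Lemma \ref{estimates}(2).
\item[(c)] $\ICS_d|_{Z'}$ is concentrated in degrees less than $-c$.
\end{enumerate}
By (b), (c), Proposition \ref{small} and the purity of $\ICS_d$, we have $|\Delta_r(x)|\le Cq^{-r(c+1)/2}$ on $Z'(\kk_r)$.

On the other hand, $\Delta$ is selfdual, so the largest weight $u$ of an $L_\alpha$ is at least $-c$. By the Chebotarev density theorem, the weight $u$ part of $\sum n_\alpha[L_\alpha]$ has nonzero trace at some $x\in Z'(\kk_r)$. The virtual stalk of $\Delta$ at $x$ then has an eigenvalue of absolute value $q^{ru/2}$ with nonzero multiplicity. Consequently $q^{-rnu/2}\Delta_{rn}(x)$ does not tend to zero as $n\to\infty$. This contradicts the bound.
\end{proof}

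\subsection{Exponential sums}

Let $\psi_r$ be the composition of $\psi$ with the trace from $\kk_r$ to $\kk$. Put
\[ b_{d,r}=\sum_i(-1)^i\Tr\big(\Fr^r\mid\BPS^i_d(W)\big). \]

\begin{proof}[Proof of Theorem \ref{thmA}]
Consider the maps
\[ \epsilon_r:\Fun\longrightarrow\CC[[t_i\mid i\in I]],\qquad f\longmapsto\sum_d\sum_{x\in\Msp_d(\kk_r)}f_r(x)\,\psi_r(\Tr W(x))\,t^{rd}. \]
Since $\Tr W$ is additive, they are ring homomorphisms and satisfy $\epsilon_1\circ\Psi^r=\epsilon_r$. The left side of Theorem \ref{thmA} is $\epsilon_1(A)$. By Theorem \ref{DTIC} and the trace formula,
\begin{equation}\label{expform} \epsilon_1(A)=\exp\Big(\sum_{d\ne0}\sum_{r\ge1}\frac{b_{d,r}}{q^{-r/2}-q^{r/2}}\,\frac{t^{rd}}r\Big). \end{equation}
Now insert the convergent expansion $(q^{-r/2}-q^{r/2})^{-1}=-\sum_{j\ge0}q^{-r(j+1/2)}$.
\end{proof}

\begin{example}\rm
For two loops we have $\Msp_1=\AA^2$ and $\Msp_2=\AA^5$. So a sum over pairs of $2\times2$ matrices reduces to commutative sums in two and in five variables. For $W=0$, the coefficient of $t^2$ in Theorem \ref{thmA} reads
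\[ \frac{q^{6}}{|\Gl(2,\kk)|}=\frac1{(1-q^{-1})(1-q^{-2})}+\frac{q^2}{1-q^{-1}}. \]
\end{example}

\section{The noncommutative Deligne theorem}

\subsection{Degeneration to the leading term}

Fix $d$ with $\Msp_d^s\ne\emptyset$, and write $P=\ICS_d\otimes\Lin_\psi(\Tr W)$. This is a pure perverse sheaf of weight zero. On $\Msp_d\times\AA^1$, consider the function
\[ F(x,z)=\sum_{k=1}^Dz^{D-k}\Tr W_k(x). \]
For $z\ne0$ we have $F(x,z)/z^D=\Tr W(z^{-1}x)$. Let $j:\Msp_d\times\GG_m\hookrightarrow\Msp_d\times\AA^1$ be the inclusion, and put
\[ K=(\ICS_d\boxtimes\Ql[1])\otimes\Lin_\psi(F/z^D) \]
on $\Msp_d\times\GG_m$. This is the pull-back of $P[1]$ along $(x,z)\mapsto z^{-1}x$. In particular, $K$ is perverse and equivariant for the diagonal action of $\GG_m$. We define $\Phi$ by the distinguished triangle
\[ j_!K\longrightarrow j_*K\longrightarrow\Phi. \]

\begin{lemma}\label{support}
The complex $\Phi$ is supported on $Y_d\times\{0\}$.
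\end{lemma}
\begin{proof}
We may work over $\bar\kk$. By the decomposition theorem, $\ICS_d$ is a direct summand of a shift of $\pi_{d*}\Ql$. Since $\pi_d$ is proper, it suffices to prove the following statement on $\Hilb_d\times\AA^1$: the $*$-extension of $\Lin_\psi(F/z^D)$ vanishes at $(y,0)$ whenever the representation underlying $y$ is not a module over the Jacobi algebra of $W_D$.

At such a point the differential of $\Tr W_D$ is nonzero, so the map $(F,z):\Hilb_d\times\AA^1\to\AA^2$ is smooth. By smooth base change, it remains to see that the $*$-extension of $\Lin_\psi(u/z^D)$ from $\AA^1\times\GG_m$ to $\AA^2$ vanishes on $z=0$.

By \cite[2.4.4]{KL}, the extension by zero of $\Lin_\psi(u/z)$ is universally locally acyclic over the $z$-line. Base change along $z\mapsto z^D$ gives the same property for the extension by zero $\overline\Lin$ of $\Lin_\psi(u/z^D)$. By local acyclicity, the $*$-extension is the tensor product of $\overline\Lin$ with the pull-back of $(\GG_m\hookrightarrow\AA^1)_*\Ql$. This vanishes on $z=0$.
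\end{proof}

\begin{lemma}\label{contraction}
There are Frobenius equivariant isomorphisms
\begin{eqnarray*}
\Ho^*(\Phi)&\cong&\Ho^*(\Msp_d,P)\otimes\Ho^*(\GG_m)[1],\\
\Ho_c^*(\Phi)&\cong&\Ho_c^*(\Msp_d,P)\otimes\Ho_c^*(\GG_m)[2].
\end{eqnarray*}
\end{lemma}
\begin{proof}
The cohomology of an equivariant complex on a cone is its stalk at the vertex \cite{Springer}. Since $\Msp_d\times\AA^1$ is a cone whose vertex lies in $z=0$, we get $\Ho^*(j_!K)=0$. Applying this to $-W$ and dualizing gives $\Ho_c^*(j_*K)=0$. Therefore $\Ho^*(\Phi)=\Ho^*(K)$ and $\Ho^*_c(\Phi)=\Ho^*_c(K)[1]$. In the coordinates $(z^{-1}x,z)$ we have $K=P\boxtimes\Ql[1]$, and the K\"unneth formula applies.
\end{proof}

\begin{proposition}\label{vanishing}
The group $\BPS^i_d(W)$ has weights at most $i$, and it vanishes unless $0\le i\le\delta_d$. If $\delta_d=0$, then $\BPS^0_d(W)$ is pure of weight zero.
\end{proposition}
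\begin{proof}
The weight bound holds because $P$ is pure of weight zero. As $\Msp_d$ is affine, Artin's theorem gives $\Ho^i_c(P)=0$ for $i<0$ and $\Ho^i(P)=0$ for $i>0$.

The embedding $j$ is affine, so $j_!K$ and $j_*K$ are perverse. Thus $\Phi$ lies in perverse degrees $-1$ and $0$. By Lemma \ref{support}, its support has dimension at most $\delta_d$. Its cohomology sheaves, and hence $\Ho^*(\Phi)$, therefore vanish in degrees below $-\delta_d-1$. Lemma \ref{contraction} shows that $\Ho^i(P)=0$ for $i<-\delta_d$. The same holds for $-W$, and duality gives $\Ho^i_c(P)=0$ for $i>\delta_d$.

If $\delta_d=0$, then $\Phi$ has finite support, so $\Ho^*_c(\Phi)=\Ho^*(\Phi)$. In degree $-1$, Lemma \ref{contraction} yields a Frobenius equivariant isomorphism $\Ho^0_c(P)\cong\Ho^0(P)$. The left side has weights at most zero, and the right side has weights at least zero.
\end{proof}

\subsection{The estimate}

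\begin{lemma}\label{betti}
The total dimension of $\BPS^*_d(W)$ is bounded in terms of $Q$, $d$ and $D$.
\end{lemma}
\begin{proof}
Up to a shift, it is a direct summand of $\Ho^*_c(\Hilb_d,\Lin_\psi(\Tr W))$. A point $(V,v_1,v_2)$ has a basis consisting of paths applied to $v_1$ and $v_2$, where the set of paths is closed under taking initial segments. Each choice of such paths defines an open chart of $\Hilb_d$. This chart is an affine space whose coordinates are matrix entries of the arrows, cf.\ \cite{ER}. On it, $\Tr W$ is a polynomial of degree at most $D$, and the other charts are complements of determinants of bounded degree. The number of charts is bounded as well. The claim now follows from excision and Katz's bound for the Betti numbers of exponential sums \cite[Theorem 12]{Ka2}, which depends only on the numbers of variables and equations and on the degrees.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
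Only the estimate remains. By Proposition \ref{vanishing} and Lemma \ref{betti}, we have $b_{e,r}=O(q^{r\delta_e/2})$. The coefficient of $t^d$ in (\ref{expform}) is a finite sum indexed by decompositions $d=\sum_kr_ke^k$. By (\ref{superadd}), the term of such a decomposition is $O(q^{(\delta_d-\sum_kr_k)/2})$. Only one decomposition has $\sum_kr_k=1$. Using $|G_d(\kk)|=q^{\dim G_d}(1+O(q^{-1}))$ and $\chi(d,d)=\dim G_d-\dim X_d$, we obtain
\begin{equation}\label{asymptotic} q^{-\nu_d/2}S_d(W)=(-1)^{\chi(d,d)+1}\,b_{d,1}+O(q^{(\delta_d-1)/2}). \end{equation}
All implied constants depend only on $Q$, $d$ and $D$.
\end{proof}

\begin{example}\rm
Take two loops $x,y$ of weights $3$ and $2$. Let $p\ne2$ and $W_8=x^2y+y^4$. The Jacobi relations are $xy+yx=0$ and $x^2+4y^3=0$. They show that $x$ both commutes and anticommutes with $y^3$, so $x^3=y^6=0$. The Jacobi algebra is thus graded and finite dimensional, and $\delta_d=0$ for all $d$. For every potential with leading term $W_8$, all BPS cohomology is therefore pure and concentrated in degree zero.
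\end{example}

\section{Monodromy of BPS cohomology}

In this section $\kk=\FF_p$, all arrows have weight one, and $\Pot=\Pot_D$. Over an extension $\kk_r$ we use the character $\psi_r$. We put $N=10n$, so the assumptions of Theorem \ref{thmC} read $p>N$ and $D\ge2N^2$. Endomorphisms and semisimplicity of sheaves refer to $\bar\kk$.

\subsection{The Fourier transform}

Taking traces of cycles defines morphisms $\tau_d:\Msp_d\to\Pot^\vee$ to the dual vector space. They satisfy $\tau_{d+e}(x\oplus y)=\tau_d(x)+\tau_e(y)$.

\begin{lemma}\label{tau}
If $|d|\le N$, then $\tau_d$ is finite and injective on geometric points.
\end{lemma}
\begin{proof}
Let $V,V'$ be semisimple of dimension $d$ with $\tau_d(V)=\tau_d(V')$. The image $\Lambda$ of the path algebra in $\End_{\bar\kk}(V)\times\End_{\bar\kk}(V')$ is semisimple of dimension at most $2N^2$. Its filtration by path length increases strictly until it stabilizes, so $\Lambda$ is spanned by paths of length at most $D$. Hence the characters of $V$ and $V'$ agree on $\Lambda$. Evaluating at primitive idempotents shows that every simple module has the same multiplicity modulo $p$ in $V$ and in $V'$. These multiplicities are less than $p$, so $V\cong V'$. An injective graded morphism of cones is finite.
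\end{proof}

For a complex $K$ on $\Msp_d$, let $\Four(K)$ be the compactly supported push-forward of $K\otimes\Lin_\psi(\Tr W(x))$ along $\Msp_d\times\Pot\to\Pot$. The stalk of $\Four(\ICS_d)$ at $W$ is $\BPS^*_d(W)$. By the K\"unneth formula, $\Four$ is symmetric monoidal:
\[ \Four(K*K')\cong\Four(K)\otimes\Four(K'). \]
Moreover, $\Four(K)[\dim\Pot]$ is the Fourier--Deligne transform of $\tau_{d!}K$. That transform is an equivalence which preserves perversity and purity \cite{KL}, \cite{Laumon}.

\begin{proposition}\label{faithful}
Let $K$ be a semisimple perverse sheaf on $\Msp_d$, where $2|d|\le N$. On every sufficiently small dense open $U\subset\Pot$, the complex $\Four(K)$ is a lisse sheaf in degree zero, and
\[ \End(K)\cong\End(\Four(K)|_U). \]
If $K$ is pure of weight zero, then so is this lisse sheaf.
\end{proposition}
\begin{proof}
By Lemma \ref{tau}, $\tau_d$ is a universal homeomorphism onto a closed subset. So $K\mapsto\Four(K)[\dim\Pot]$ is fully faithful, and it preserves simple perverse sheaves and purity. It suffices to show that $\Four(K)$ has full support if $K$ is simple.

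Let $c$ be the codimension of this support. At its generic point, $\Four(K)$ has a nonzero stalk concentrated in degree $c$. Hence $\Four(K*K)$ has a nonzero stalk there in degree $2c$. But $K*K$ is perverse and $\tau_{2d}$ is finite, so $\Four(K*K)[\dim\Pot]$ is perverse. This forces $2c\le c$, so $c=0$.
\end{proof}

\subsection{Tensor products}

\begin{lemma}\label{regular}
Let $d^1,\ldots,d^k\in\Sigma_n$ be distinct, and let $a_1,\ldots,a_k$ be positive integers. Then
\[ K=\ICS_{d^1}^{*a_1}*\cdots*\ICS_{d^k}^{*a_k} \]
is a semisimple perverse sheaf with $\dim\End(K)=a_1!\cdots a_k!$. The group $\Gamma=\prod_iS_{a_i}$ acts on the stalk of $K$ at a general point of its support by the regular representation.
\end{lemma}
\begin{proof}
Let $X=\prod_i\Msp_{d^i}^{a_i}$, and let $Z$ be its image under the finite map $\oplus$. Let $X^\circ\subset X$ be the open subset of tuples of pairwise non-isomorphic simple representations. It is nonempty by the definition of $\Sigma_n$. It is smooth and geometrically irreducible, and $\Gamma$ acts freely on it.

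The direct sum of a tuple in $X^\circ$ has exactly $\sum_ia_i$ composition factors. If it is written as a sum of $\sum_ia_i$ nonzero representations, then all of them are simple. By the Jordan--H\"older theorem, the fibers of $\oplus$ through points of $X^\circ$ are therefore the $\Gamma$-orbits.

Thus the image $Z^\circ$ of $X^\circ$ is open in $Z$, and $X^\circ/\Gamma\to Z^\circ$ is a universal homeomorphism. So $K|_{Z^\circ}$ is a shift of the local system attached to the regular representation of $\Gamma$. Finite push-forwards commute with intermediate extensions, so $K$ is the intermediate extension of $K|_{Z^\circ}$. Finally, the Koszul signs twist the action of $\Gamma$ by a character, which does not change the regular representation.
\end{proof}

We use the following case of Larsen's conjecture. Its proof relies on the classification of finite simple groups.

\begin{theorem}[Guralnick, Tiep {\cite[Theorem 1.4]{GT}}]\label{larsen}
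Let $V$ be a complex vector space of dimension at least $5$. Let $G\subset\Gl(V)$ be a Zariski closed subgroup with reductive identity component. If $\dim\End_G(V^{\otimes4})=24$, then $G$ contains $\Sl(V)$.
\end{theorem}

\subsection{The Sato--Tate law}

\begin{proof}[Proof of Theorem \ref{thmC}]
Choose $U$ such that Proposition \ref{faithful} applies on $U$ to all convolutions of at most five of the complexes $\ICS_e$ with $|e|\le n$. This is possible since $2\cdot5n=N$. Put $\VV_d=\Four(\ICS_d)|_U$.

(1) By Proposition \ref{faithful}, $\VV_d$ is a lisse sheaf which is pure of weight zero. For $d\in\Sigma_n$, Lemma \ref{regular} shows that the sign isotypic summand of $\ICS_d^{*5}$ is nonzero. Its image on $U$ under $\Four$ is $\bigwedge^5\VV_d$, and this is nonzero by Proposition \ref{faithful}. Hence $r_d\ge5$.

(2) Let $G\subset\prod_{d\in\Sigma_n}\Gl(r_d)$ be the geometric monodromy group. The $\VV_d$ are geometrically irreducible, so the identity component of $G$ is reductive. Proposition \ref{faithful} and Lemma \ref{regular} give
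\[ \dim\End_G(\VV_d^{\otimes4})=24\qquad\mbox{and}\qquad\dim\End_G(\VV_d\otimes\VV_e)=1\quad\mbox{for }d\ne e. \]
By the first equation and Theorem \ref{larsen}, $G$ surjects onto each $\PGl(r_d)$.

Suppose that $G$ does not surject onto $\PGl(r_d)\times\PGl(r_e)$ for some $d\ne e$. By Goursat's lemma, its image is the graph of an isomorphism. The two adjoint representations of $G$ are then isomorphic, and they are selfdual. So $\VV_d\otimes\VV_d^\vee\otimes\VV_e\otimes\VV_e^\vee$ has at least two independent invariants, contrary to the second equation.

A subgroup of a finite product of nonabelian simple groups which surjects onto every pair of factors is the whole product. Thus $G$ surjects onto $\prod_d\PGl(r_d)$. Taking commutators shows that $G$ contains $\prod_d\Sl(r_d)$.

(3) Consider the lisse sheaf $\bigoplus_d\VV_d\otimes\VV_d^\vee$, which is pure of weight zero. By (2), its geometric and arithmetic monodromy groups both equal $\prod_d\PGl(r_d)$. Deligne's equidistribution theorem \cite{Weil2}, \cite[9.2.6]{KaSa} therefore applies. As $q\to\infty$, the Frobenius classes at the points $W\in U(\FF_q)$ become equidistributed in the product of the projective unitary groups. Since $|b_{d,1}|^2$ is the trace of Frobenius on $\VV_d\otimes\VV_d^\vee$, the tuple $(|b_{d,1}|)_d$ converges in law to $(|\Tr g_d|)_d$.

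For $W\in U(\FF_q)$, all $b_{e,r}$ with $|e|\le n$ are bounded independently of $q$, $r$ and $W$. The computation leading to (\ref{asymptotic}) then gives
\[ q^{-\nu_d/2}|S_d(W)|=|b_{d,1}|+O(q^{-1/2}). \]
Finally, the proportion of points of $\Pot(\FF_q)$ outside $U$ tends to zero.
\end{proof}

\begin{example}\rm
Take $m\ge2$ loops and a random noncommutative polynomial $W$ as in Theorem \ref{thmC}. The $n$ numbers
\[ q^{-((m+1)d^2-1)/2}\,\Big|\sum_{x_1,\ldots,x_m\in\mathrm{Mat}(d,\FF_q)}\psi\big(\Tr W(x_1,\ldots,x_m)\big)\Big|,\qquad d=1,\ldots,n, \]
become independent as $q\to\infty$. Each limit law has $2k$-th moment $k!$ for $k\le5$.
\end{example}

\end{document}
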